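\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\title{Derivation of the Vlasov-Navier-Stokes equations \\ from a two-dimensional fluid-solid system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
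We study $N$ rigid discs moving freely in a viscous incompressible fluid on the two-dimensional torus. The fluid obeys the Navier-Stokes equations with the no-slip condition, and the discs obey Newton's laws. Each disc has mass $1/N$, and the radius has the critical size for which the total drag is of order one. For independent initial positions and velocities we prove that, on any bounded time interval and with probability tending to one, no collision occurs and every weak solution stays within $O((\ln N)^{2}/\sqrt{N})$ of the Vlasov-Navier-Stokes dynamics. The data need not be small or monokinetic.
\end{abstract}

\section{Introduction}

This paper deals with two descriptions of a cloud of small heavy particles in a planar viscous fluid. In the first one the particles are rigid bodies, which interact with the fluid through their boundary only. In the second one they are represented by a density in phase space, coupled to the fluid by a friction force: this is the Vlasov-Navier-Stokes system. We prove that the second description is the limit of the first one as the number of particles tends to infinity.

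The fluid and the particles fill the torus $\T^{2}=\R^{2}/\Z^{2}$. For a point of $\T^{2}$ or of $\T^{2}\times\R^{2}$, the symbol $|\cdot|$ stands for its distance to the origin. The particles are $N$ homogeneous open discs of radius $\eps=\eps_{N}\in(0,1)$. At time $t$ the solid domains and the fluid domain are
\[
\mathcal{S}_{i}(t):=B(x_{i}(t),\eps), \quad 1\leq i\leq N, \qquad
\mathcal{F}(t):=\T^{2}\setminus\bigcup_{i}\overline{\mathcal{S}_{i}(t)} .
\]
We write $v_{i}:=x_{i}'$ for the velocity of the $i$-th disc and $\omega_{i}$ for its angular velocity. The mass and the moment of inertia of each disc are
\[
m:=\frac{1}{N}, \qquad \mathcal{J}:=\frac{\eps^{2}}{2N}.
\]
The density and the viscosity of the fluid are equal to $1$. In the plane the drag coefficient of a small disc is $4\pi/|\ln\eps|$ at leading order. We therefore fix $\kappa>0$ and assume that
\begin{equation} \label{Scaling}
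\left| \frac{4\pi N}{|\ln\eps|}-\kappa \right| \leq N^{-1/2},
\end{equation}
for instance $\eps=e^{-4\pi N/\kappa}$. This is the critical size in the homogenization of planar viscous flows, see \cite{Allaire}.

\subsection{The fluid-solid system}

At the microscopic level the equations are
\begin{gather}
\label{FS1}
\partial_{t}u+(u\cdot\nabla)u-\Delta u+\nabla p=0, \quad \div u=0 \quad \text{in } \mathcal{F}(t),\\
\label{FS2}
u=v_{i}+\omega_{i}(x-x_{i})^{\perp} \quad \text{on } \partial\mathcal{S}_{i}(t),\\
\label{FS3}
m\,v_{i}'=-\int_{\partial\mathcal{S}_{i}(t)}\Sigma n\,ds, \qquad
\mathcal{J}\omega_{i}'=-\int_{\partial\mathcal{S}_{i}(t)}\Sigma n\cdot(x-x_{i})^{\perp}\,ds .
\end{gather}
Here $\Sigma:=-p\Id+2Du$, where $Du$ is the symmetric part of $\nabla u$, the normal $n$ points out of the fluid, and $\perp$ is the rotation of angle $\pi/2$.

We extend $u$ to each disc by its rigid velocity, and we set $\rho:=1$ in the fluid and $\rho:=1/(N\pi\eps^{2})$ in the discs. The initial data are a configuration
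\[
\z=(z_{1}^{0},\dots,z_{N}^{0}), \qquad z_{i}^{0}=(x_{i}^{0},v_{i}^{0})\in\T^{2}\times\R^{2},
\]
angular velocities $\omega_{i}^{0}$, and a divergence free field $u_{0}^{N}\in L^{2}(\T^{2})$ equal to $v_{i}^{0}+\omega_{i}^{0}(x-x_{i}^{0})^{\perp}$ in $\mathcal{S}_{i}(0)$.

\begin{Definition}[see \cite{Feireisl,SST}] \label{DefWeak}
A weak solution of \eqref{FS1}-\eqref{FS3} on $[0,T_{0}]$ consists of Lipschitz paths $x_{i}$ starting from $x_{i}^{0}$, for which the open discs $\mathcal{S}_{i}(t)$ are disjoint, of functions $\omega_{i}\in L^{\infty}(0,T_{0})$, and of a divergence free field $u\in L^{\infty}(0,T_{0};L^{2}(\T^{2}))\cap L^{2}(0,T_{0};H^{1}(\T^{2}))$, with the following properties.
\begin{itemize}
\item For almost every $t$, one has $u=v_{i}+\omega_{i}(x-x_{i})^{\perp}$ in $\mathcal{S}_{i}(t)$, where $v_{i}=x_{i}'$.
\item For every divergence free $\phi\in C^{\infty}_{c}([0,T_{0})\times\T^{2};\R^{2})$ such that $D\phi$ vanishes in a space-time neighborhood of the closed discs,
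\begin{equation} \label{Weak}
\int_{\T^{2}}\rho(0)\,u_{0}^{N}\cdot\phi(0)
+\int_{0}^{T_{0}}\!\!\int_{\T^{2}}\Big(\rho\,u\cdot\big(\partial_{t}\phi+(u\cdot\nabla)\phi\big)-2Du:D\phi\Big)=0 .
\end{equation}
\item For almost every $t$,
\begin{equation} \label{EI}
\frac12\int_{\T^{2}}\rho(t)|u(t)|^{2}+2\int_{0}^{t}\!\!\int_{\T^{2}}|Du|^{2}\leq\frac12\int_{\T^{2}}\rho(0)|u_{0}^{N}|^{2}.
\end{equation}
\end{itemize}
\end{Definition}

Global weak solutions are constructed by penalization in \cite{SST,Feireisl}. These papers treat a bounded container, and their construction applies to the torus as well. No existence result for \eqref{FS1}-\eqref{FS3} enters our proofs, since we shall describe every weak solution.

\subsection{The Vlasov-Navier-Stokes system}

At the macroscopic level the unknowns are a velocity field $\bar u(t,x)$ and a probability density $f(t,x,v)$, which satisfy
\begin{gather}
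\label{VNS1}
\partial_{t}f+v\cdot\nabla_{x}f+\kappa\div_{v}\big((\bar u-v)f\big)=0,\\
\label{VNS2}
\partial_{t}\bar u+(\bar u\cdot\nabla)\bar u-\Delta\bar u+\nabla\bar p=\bar g:=\kappa\int_{\R^{2}}(v-\bar u)f\,dv, \qquad \div\bar u=0 .
\end{gather}
Throughout the paper the initial data $(u_{0},f_{0})$ are such that
\begin{equation} \label{Data}
u_{0}\in W^{1,\infty}(\T^{2}), \quad \div u_{0}=0, \quad f_{0}\text{ is a bounded probability density with compact support.}
\end{equation}
The Cauchy problem for this system is well understood.

\begin{Theorem}[see \cite{BDGM,HMMM}] \label{ThmVNS}
Under assumption \eqref{Data}, the system \eqref{VNS1}-\eqref{VNS2} has a unique global weak solution of finite energy. For every $T>0$ one has $\bar u\in C([0,T]\times\T^{2})\cap L^{\infty}(0,T;W^{1,\infty}(\T^{2}))$, and $f$ is bounded with compact support in $[0,T]\times\T^{2}\times\R^{2}$. Moreover $f(t)$ is the image of $f_{0}$ by the flow $\bar z(t,\cdot)=(\bar x,\bar v)(t,\cdot)$ of
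\begin{equation} \label{Char}
\bar x'=\bar v, \qquad \bar v'=-\bar F, \qquad \bar F:=\kappa\big(\bar v-\bar u(t,\bar x)\big).
\end{equation}
\end{Theorem}

The regularity part of this statement is a standard bootstrap, which we recall in the appendix.

\subsection{The limit of many discs}

We draw the initial states $z_{i}^{0}$ independently with law $f_{0}$, and we denote by $\PP:=f_{0}^{\otimes N}$ the law of $\z$. The remaining data are only required to satisfy
\begin{equation} \label{Prepared}
\|u_{0}^{N}-u_{0}\|_{L^{2}(\mathcal{F}(0))}^{2}+\mathcal{J}\sum_{i}|\omega_{i}^{0}|^{2}\leq N^{-10}.
\end{equation}
Here is our main result.

\begin{Theorem} \label{ThmMain}
Let $T>0$, and assume \eqref{Scaling} and \eqref{Data}. There exist $C>0$ and, for all large $N$, a Borel set $\mathcal{E}_{N}\subset(\T^{2}\times\R^{2})^{N}$ with
\[
\PP(\mathcal{E}_{N})\geq1-N^{-1/2}
\]
such that the following holds. Let $\z\in\mathcal{E}_{N}$ and $T_{0}\leq T$, and consider any weak solution of \eqref{FS1}-\eqref{FS3} on $[0,T_{0}]$ which starts from $\z$ and satisfies \eqref{Prepared}. Then
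\begin{equation} \label{NoCollision}
|x_{i}(t)-x_{j}(t)|\geq N^{-3} \quad \text{for all } i\neq j \text{ and all } t\in[0,T_{0}],
\end{equation}
and for almost every $t\in[0,T_{0}]$,
\begin{equation} \label{Rate}
\|u(t)-\bar u(t)\|_{L^{2}(\T^{2})}+\max_{1\leq i\leq N}\big|(x_{i},v_{i})(t)-\bar z(t,z_{i}^{0})\big|\leq C\,\frac{(\ln N)^{2}}{\sqrt{N}} .
\end{equation}
\end{Theorem}

Let us comment on this statement. Since $\eps$ is exponentially small, \eqref{NoCollision} excludes collisions. Estimate \eqref{Rate} expresses the propagation of chaos: all the discs stay close to independent characteristics of \eqref{VNS1}. As the flow $\bar z$ is Lipschitz, the empirical measure $f^{N}(t):=\frac1N\sum_{i}\delta_{(x_{i},v_{i})(t)}$ satisfies, in the Wasserstein distance,
\[
W_{1}\big(f^{N}(t),f(t)\big)\leq C\,\frac{(\ln N)^{2}}{\sqrt{N}}+C\,W_{1}\Big(\frac1N\sum_{i}\delta_{z_{i}^{0}},f_{0}\Big),
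\]
and the right hand side tends to $0$ in probability by the law of large numbers.

The set $\mathcal{E}_{N}$ depends neither on $u_{0}^{N}$ nor on the weak solution. Condition \eqref{Prepared} can be met for every $\z\in\mathcal{E}_{N}$. It suffices to take $\omega_{i}^{0}=0$ and to modify $u_{0}$ in the balls $B(x_{i}^{0},2\eps)$ by cutting off a stream function, as in \eqref{DefW} below; the left hand side of \eqref{Prepared} is then $O(N\eps^{2})$.

\medskip
We now review earlier work. The derivation of \eqref{VNS1}-\eqref{VNS2} from a fluid-solid system is a long-standing question, and partial answers are of several kinds.

When the positions and the velocities of the particles are prescribed, the friction term in \eqref{VNS2} is the Brinkman force. It was obtained by Allaire \cite{Allaire}, by Desvillettes, Golse and Ricci \cite{DGR} and by Hillairet \cite{Hillairet} for steady flows, and in \cite{FNN} for unsteady flows past fixed obstacles. For bodies moving freely in a Navier-Stokes fluid, the papers \cite{LT,FRZ} treat regimes in which the bodies have no effect on the limit flow; see also the recent preprint \cite{BFRZ} on clusters of balls.

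Coupled limits are known when the fluid obeys the steady Stokes equations in dimension three. H\"ofer \cite{Hofer} and Mecherbet \cite{Mecherbet} treated particles without inertia, H\"ofer and Schubert \cite{HS} particles with vanishing inertia, and H\"ofer, Mecherbet and Schubert \cite{HMS} derived the Vlasov-Stokes system in the monokinetic case, where the limit velocity of a particle is a function of its position.

Finally, Flandoli, Leocata and Ricci \cite{FLR1,FLR2} obtained systems of Vlasov-Navier-Stokes type from point particles for which a mollified drag law is postulated, and a formal derivation from kinetic theory is given in \cite{BDGR}.

To our knowledge, Theorem \ref{ThmMain} is the first derivation of the Vlasov-Navier-Stokes system from a fluid-solid system, in any dimension. The inertia of the fluid and that of the particles are both kept, the drag law is proved, and the trajectories of the limit system may cross in physical space. The proof uses in an essential way that the critical radius is exponentially small, and it does not settle the three-dimensional problem.

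\medskip
The main difficulty comes from the crossings. Two discs which meet may exchange a large part of their momentum, and one has to show that this does not happen. A mean-field estimate cannot do so: its precision is $N^{-1/2}$ at best, whereas $N$ independent planar trajectories typically come within $N^{-2}$ of each other. For finite-dimensional systems one may appeal to Liouville's theorem, as in \cite{DP}, but here the fluid is part of the state. We show instead that the relative state of two particles depends in a non-degenerate way on the initial state of one of them. This requires a comparison of two solutions whose particles are at different places, with constants that do not see the singularity of the flow near a particle.

This comparison has an analogue in the uniqueness proof of Glass and Sueur \cite{GS}. They subtract two solutions only after moving the body of one onto the body of the other, by a map which is rigid near the body. The resulting errors contain derivatives which are too singular in time. However they are multiplied by the difference of the displacements, which is at most the elapsed time multiplied by the difference of the velocities, and this factor absorbs the singularity. A similar factor appears here for one particle at a time, the map being a translation; see \eqref{Self}. We also share with \cite{GS} the device of comparing a weak solution, by an energy estimate, with the regular solution of an auxiliary system in which the motion of the bodies is prescribed.

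Three ingredients come from earlier work. The use of correctors around small holes goes back to \cite{CM,Allaire}. Our auxiliary system is of the type considered in \cite{FLR1,FLR2}. The comparison with independent characteristics in the maximum norm, and the integration in time of a singular interaction along an encounter, are familiar from the mean-field theory of Vlasov equations \cite{HJ,LP}.

\subsection{Structure of the paper}

From now on $T$ is fixed. The letters $C$ and $c$ denote positive constants which depend only on $T$, $\kappa$, $u_{0}$ and $f_{0}$, and $N$ is assumed to be large in terms of the same quantities. We write $\|\cdot\|_{q}$ for the norm of $L^{q}(\T^{2})$. We use the parameters
\begin{equation} \label{Scales}
r:=N^{-20}, \qquad \delta:=N^{-1/2}(\ln N)^{2}, \qquad \sigma:=N^{-9/20}, \qquad \beta:=N^{-2/5}, \qquad \lambda:=(\ln N)^{3/4}.
\end{equation}
Thus $\eps\leq e^{-cN}\ll r\ll\delta\ll\sigma\ll\beta$, and $e^{C\lambda}$ grows more slowly than any power of $N$.

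Section \ref{SecBasic} contains two lemmas on the Stokes equations. In Section \ref{SecAux} we study an auxiliary system in which each disc is replaced by a force spread over a ball of radius $r$. We prove its mean-field limit, compare two of its solutions, and deduce that close encounters are unlikely. In Section \ref{SecProof} we show that weak solutions of \eqref{FS1}-\eqref{FS3} follow the auxiliary system with high precision, which gives Theorem \ref{ThmMain}. The appendix is devoted to Theorem \ref{ThmVNS}.

\section{Two basic lemmas}
\label{SecBasic}

Fix two smooth radial functions $\chi_{0}$ and $\chi_{1}$, supported in $\{1/2<|x|<1\}$, such that $\int\chi_{0}=\int|x|^{2}\chi_{1}=1$ and $\int\chi_{1}=\int|x|^{2}\chi_{0}=0$. We set
\[
\chi(x):=r^{-2}\big(\chi_{0}+(\eps/r)^{2}\chi_{1}\big)(x/r),
\]
so that
\begin{equation} \label{Moments}
\int\chi=1, \qquad \int|x|^{2}\chi=\eps^{2}, \qquad |\nabla^{k}\chi|\leq C_{k}r^{-2-k}.
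\end{equation}
Functions supported in a small ball are identified with functions on $\T^{2}$. We denote by $\nu_{a}$ the uniform probability measure on the circle $\{|x|=a\}$. The first lemma provides a compactly supported flow which transfers a force from the boundary of a disc to the scale $r$.

\begin{Lemma} \label{LemCorrector}
There exist numbers $\mu_{1}=\frac{1}{4\pi}\ln(r/\eps)+O(1)$ and $\mu_{2}=O(1)$, and a Lipschitz field $\Phi$ of symmetric matrices, with divergence free columns and vanishing outside $B(0,r)$, such that
\begin{gather}
\label{Phi1}
\Phi=\mu_{1}\Id \ \text{ in } B(0,\eps), \qquad \int\chi\,\Phi=\mu_{2}\Id,\\
\label{Phi2}
|\nabla\Phi(x)|\leq\frac{C}{|x|}, \qquad |\Phi(x)|\leq C\ln\frac{r}{|x|} \qquad \text{in } B(0,r).
\end{gather}
Moreover, for every $e\in\R^{2}$ and every divergence free $w\in H^{1}(\T^{2})$,
\begin{equation} \label{Phi3}
\int\nabla(\Phi e):\nabla w=e\cdot\Big(\int w\,d\nu_{\eps}-\int\chi\,w\Big).
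\end{equation}
\end{Lemma}

\begin{proof}
Let $E(x):=\frac{1}{8\pi}|x|^{2}\ln|x|$ be the fundamental solution of $\Delta^{2}$ in $\R^{2}$. The mean value formula for biharmonic functions, and the symmetry between $|x|$ and $a$, give
\[
8\pi\,(E*\nu_{a})(x)=(|x|^{2}+a^{2})\ln\max(|x|,a)+\min(|x|,a)^{2}.
\]
For $|x|\geq a$ this is an affine function of $a^{2}$. Since $\chi=\int\nu_{|y|}\,\chi(y)\,dy$, it follows from \eqref{Moments} that $\Psi:=E*(\nu_{\eps}-\chi)$ vanishes outside $B(0,r)$. We set $\Phi:=\nabla^{2}\Psi-(\Delta\Psi)\Id$. Then $\div(\Phi e)=0$ and
\[
-\Delta(\Phi e)+\nabla(e\cdot\nabla\Delta\Psi)=(\nu_{\eps}-\chi)\,e .
\]
This gives \eqref{Phi3} for smooth $w$, and then for all $w$ by density. Differentiating the formula for $E*\nu_{a}$, we find $\Phi=\Theta_{\eps}-\int\Theta_{|y|}\,\chi(y)\,dy$, where
\[
4\pi\,\Theta_{a}(x):=-\ln\max(|x|,a)\,\Id+\Big(1-\frac{a^{2}}{|x|^{2}}\Big)_{+}\Big(\frac{x\otimes x}{|x|^{2}}-\frac12\Id\Big).
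\]
Each $\Theta_{a}$ is Lipschitz and constant in $B(0,a)$, and $|\nabla\Theta_{a}(x)|\leq C/|x|$ uniformly in $a$. This yields the first bound in \eqref{Phi2}, and the second one follows by integration from $|x|=r$. The first identity in \eqref{Phi1} holds with $\mu_{1}=\frac{1}{4\pi}\int\ln(|y|/\eps)\chi(y)\,dy$. The second one holds because the traceless part of $\Theta_{a}$ has zero mean on circles, and $\mu_{2}=O(1)$ by \eqref{Phi2}.
\end{proof}

We define the friction coefficient
\begin{equation} \label{KappaN}
\kappa_{N}:=\frac{N}{\mu_{1}+\mu_{2}}.
\end{equation}
By \eqref{Scaling} we have $|\kappa_{N}-\kappa|\leq CN^{-1/2}\leq\delta$ and $\|\Phi\|_{\infty}\leq CN$.

\medskip
The second lemma concerns the unsteady Stokes equations. Let $\Gamma(t,x)$ be the kernel of $e^{t\Delta}\mathbf{P}$, where $\mathbf{P}$ is the Leray projector on $\T^{2}$. We set
\[
G:=\chi*\Gamma, \qquad K:=\chi*\chi*\Gamma, \qquad \Lambda(t,x):=\sqrt{t}+r+|x|,
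\]
where the convolutions are in the space variable.

\begin{Lemma} \label{LemKernel}
For $0<t\leq T$, $x,y\in\T^{2}$ and $k=0,1,2$, one has
\begin{gather}
\label{Ker1}
|\nabla^{k}\Gamma(t,x)|\leq C(\sqrt{t}+|x|)^{-2-k}, \qquad |\nabla^{k}G(t,x)|+|\nabla^{k}K(t,x)|\leq C\Lambda(t,x)^{-2-k},\\
\label{Ker2}
|G(t,x)-G(t,y)|+|K(t,x)-K(t,y)|\leq C|x-y|\big(\Lambda(t,x)^{-3}+\Lambda(t,y)^{-3}\big).
\end{gather}
\end{Lemma}

\begin{proof}
Let $H_{s}$ be the periodic heat kernel. Comparing Fourier coefficients, we see that $\Gamma(t)=H_{t}\Id+\int_{t}^{\infty}\nabla^{2}H_{s}\,ds$. We have $|\nabla^{k}H_{s}(x)|\leq C_{k}s^{-1-k/2}e^{-c|x|^{2}/s}$ for $s\leq T+1$, and the derivatives of $H_{s}$ decay exponentially as $s\to\infty$. The functions $\chi*H_{s}$ and $\chi*\chi*H_{s}$ obey the same bounds with $s+r^{2}$ in place of $s$: one puts the derivatives on $\chi$ if $s\leq r^{2}$, and on $H_{s}$ otherwise. Integration in $s$ gives \eqref{Ker1}.

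To prove \eqref{Ker2}, assume that $|x|\leq|y|$. If $|x-y|\leq\Lambda(t,x)/2$ we use the mean value theorem and \eqref{Ker1} with $k=1$. Otherwise we use the triangle inequality and \eqref{Ker1} with $k=0$.
\end{proof}

For a matrix field $M$ we write $\mathcal{B}(M)(t):=\int_{0}^{t}\Gamma(t-s)*\div M(s)\,ds$. By \eqref{Ker1},
\begin{equation} \label{EstB}
|\mathcal{B}(M)(t,x)|\leq C\int_{0}^{t}\!\!\int_{\T^{2}}\frac{|M(s,y)|}{(\sqrt{t-s}+|x-y|)^{3}}\,dy\,ds\leq C\int_{0}^{t}\frac{\|M(s)\|_{\infty}}{\sqrt{t-s}}\,ds .
\end{equation}

\section{The auxiliary system}
\label{SecAux}

\subsection{Notion of solutions}

Let $\z\in(\supp f_{0})^{N}$ and $T'\leq T$, and let $X_{i}:[0,T']\to\T^{2}$ be Lipschitz paths with $X_{i}(0)=x_{i}^{0}$. The \emph{auxiliary system along the paths $X=(X_{i})$} has unknowns $U$ and $V=(V_{i})$, and reads
\begin{gather}
\label{Aux1}
\partial_{t}U+(U\cdot\nabla)U-\Delta U+\nabla P=\frac1N\sum_{j}F_{j}\,\chi(x-X_{j}), \qquad \div U=0 \quad\text{in }\T^{2},\\
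\label{Aux2}
V_{i}'=-F_{i}, \qquad F_{i}:=\kappa_{N}\big(V_{i}-(\chi*U)(t,X_{i})\big),\\
\label{Aux3}
U(0)=\chi*u_{0}, \qquad V_{i}(0)=v_{i}^{0}.
\end{gather}
We speak of the \emph{closed system} when the paths are unknown as well and satisfy $X_{i}'=V_{i}$.

For fixed $N$, both systems are globally well posed. Indeed the coupling terms are smooth in $x$, and are locally Lipschitz functions of $X$, $V$ and $U\in L^{2}(\T^{2})$. Picard iteration gives a unique local solution, with $U$ continuous in time in $H^{4}$ and $\partial_{t}U$ continuous in $H^{2}$. The identity
\begin{equation} \label{AuxEnergy}
\frac12\frac{d}{dt}\Big(\|U\|_{2}^{2}+\frac1N\sum_{i}|V_{i}|^{2}\Big)+\|\nabla U\|_{2}^{2}+\frac{1}{N\kappa_{N}}\sum_{i}|F_{i}|^{2}=0
\end{equation}
bounds $V$ and $\|U\|_{2}$, hence the right hand side of \eqref{Aux1} in every $H^{k}$. The solution is then global by the regularity theory of the planar Navier-Stokes equations. The solution of the closed system depends continuously on $\z$, so that the sets of configurations introduced below are Borel.

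Duhamel's formula gives $U=R+S$, where
\begin{equation} \label{Duhamel}
R:=e^{t\Delta}(\chi*u_{0})-\mathcal{B}(U\otimes U), \qquad
S(t,x):=\frac1N\sum_{j}\int_{0}^{t}G\big(t-s,x-X_{j}(s)\big)F_{j}(s)\,ds .
\end{equation}

\begin{Definition} \label{DefEta}
Let $0\leq\eta\leq N^{-4}$. We call $(X,V,U)$ an $\eta$-solution on $[0,T']$ with datum $\z$ if $(U,V)$ solves the auxiliary system along $X$, and $|X_{i}'-V_{i}|\leq\eta$ almost everywhere for all $i$. We then write $Z_{i}:=(X_{i},V_{i})$.
\end{Definition}

In particular the $0$-solution is the solution of the closed system.

\subsection{Typical configurations}

Given $\z$, we write $\bar z_{i}=(\bar x_{i},\bar v_{i}):=\bar z(\cdot,z_{i}^{0})$, and we denote by $\bar F_{i}$ the corresponding force in \eqref{Char}. By Theorem \ref{ThmVNS}, $\bar v_{i}$ and $\bar F_{i}$ are bounded by $C$, and
\begin{equation} \label{BiLip}
c\,|z-z'|\leq|\bar z(t,z)-\bar z(t,z')|\leq C\,|z-z'| \qquad \text{for } t\leq T.
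\end{equation}
We set
\[
\bar S(t):=\int_{0}^{t}\Gamma(t-s)*\bar g(s)\,ds, \qquad
\bar S^{N}(t,x):=\frac1N\sum_{j}\int_{0}^{t}G\big(t-s,x-\bar x_{j}(s)\big)\bar F_{j}(s)\,ds,
\]
so that $\bar u=e^{t\Delta}u_{0}-\mathcal{B}(\bar u\otimes\bar u)+\bar S$. Let $\mathcal{G}$ be the set of those $\z\in(\supp f_{0})^{N}$ such that, for all $(t,x)\in[0,T]\times\T^{2}$,
\begin{gather}
\label{G1}
\#\{j:\ |x-\bar x_{j}(t)|<\ell\}\leq C_{0}N\ell^{2} \quad \text{for all } \ell\geq\sigma,\\
\label{G2}
|\bar S^{N}(t,x)-\bar S(t,x)|\leq\delta .
\end{gather}

\begin{Lemma} \label{LemTypical}
If the constant $C_{0}$ is large enough, then $\PP(\mathcal{G})\geq1-N^{-1}$.
\end{Lemma}

\begin{proof}
The points $\bar x_{j}(t)$ are independent, with density $\int f(t)\,dv\leq C$. For fixed $(t,x,\ell)$, the left hand side of \eqref{G1} is thus a binomial variable with mean at most $aN\ell^{2}$, for some constant $a$. Its exponential has mean at most $e^{2aN\ell^{2}}$. Hence the variable exceeds $(2a+1)N\ell^{2}$ with probability at most $e^{-N\ell^{2}}\leq\exp(-N^{1/10})$. We apply this to the points $(t,x)$ of a grid of mesh $\sigma$ and to the radii $\ell=2^{k}\sigma\leq2$. Since the $\bar v_{j}$ are bounded, these polynomially many cases imply \eqref{G1} with a larger constant.

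Next, $\bar S^{N}(t,x)$ is an average of $N$ independent variables with mean $(\chi*\bar S)(t,x)$, and these are bounded by $C\ln N$ thanks to \eqref{Ker1}. As $\bar g$ is bounded, $\bar S$ is Lipschitz in $x$, so that $|\chi*\bar S-\bar S|\leq Cr$. By Hoeffding's inequality,
\[
\PP\big(|\bar S^{N}-\chi*\bar S|(t,x)>\delta/2\big)\leq4\exp\big(-c(\ln N)^{2}\big).
\]
Since $\partial_{t}G=\Delta G$, the function $\bar S^{N}$ and its mean are Lipschitz in $(t,x)$ with constant $Cr^{-4}$. A union bound over a grid of mesh $r^{5}$ gives \eqref{G2}.
\end{proof}

By the layer cake formula, \eqref{G1} implies that for every nonincreasing function $\phi\geq0$,
\begin{equation} \label{Layer}
\frac1N\sum_{j:\,|x-\bar x_{j}(t)|\geq\sigma}\phi\big(|x-\bar x_{j}(t)|\big)\leq C\int_{0}^{1}\phi(\ell)\,\ell\,d\ell .
\end{equation}

\subsection{A priori estimates}

We first show that the auxiliary system is close to the limit system as soon as its paths are.

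\begin{Lemma} \label{LemMF}
Let $\z\in\mathcal{G}$, and let $(U,V)$ solve the auxiliary system along paths $X$ on $[0,T']$. Set $\xi(t):=\max_{i}\sup_{s\leq t}|X_{i}(s)-\bar x_{i}(s)|$, and assume that $\xi(T')\leq\sigma$. Then
\[
\mathcal{D}(t):=\|U(t)-\bar u(t)\|_{\infty}+\max_{i}|V_{i}(t)-\bar v_{i}(t)|\leq C\big(\delta+\xi(t)\big) \quad\text{on } [0,T'].
\]
In particular $U$, $V_{i}$ and $F_{i}$ are bounded by $C$.
\end{Lemma}

\begin{proof}
The function $\mathcal{D}$ is continuous and $\mathcal{D}(0)\leq Cr$. Since $C(\delta+\sigma)<1$, it suffices to prove the estimate on an interval where $\mathcal{D}\leq1$. On such an interval $U$, $V_{i}$ and $F_{i}$ are bounded. As $\bar u$ is Lipschitz in $x$ and $|\kappa_{N}-\kappa|\leq\delta$, we also have
\begin{equation} \label{DiffF}
|F_{i}-\bar F_{i}|\leq C(\mathcal{D}+\xi+\delta).
\end{equation}
We write
\[
U-\bar u=e^{t\Delta}(\chi*u_{0}-u_{0})-\mathcal{B}(U\otimes U-\bar u\otimes\bar u)+(S-\bar S^{N})+(\bar S^{N}-\bar S).
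\]
The first and last terms are bounded by $Cr$ and $\delta$, and the second one is estimated by \eqref{EstB}. The third one equals
\[
\int_{0}^{t}\frac1N\sum_{j}\Big(G\big(t-s,x-X_{j}(s)\big)F_{j}(s)-G\big(t-s,x-\bar x_{j}(s)\big)\bar F_{j}(s)\Big)\,ds .
\]
Fix $s$. By \eqref{G1} and \eqref{Ker1}, the indices such that $|x-\bar x_{j}(s)|<2\sigma$ contribute at most $C\sigma^{2}/(t-s+r^{2})$ to the integrand. The integral of this quantity is at most $C\sigma^{2}\ln N\leq\delta$. For the other indices one has $|x-X_{j}(s)|\geq\frac12|x-\bar x_{j}(s)|$. By Lemma \ref{LemKernel} and \eqref{DiffF}, and since $\Lambda\leq C$, the $j$-th term is then bounded by
\[
C(\mathcal{D}+\xi+\delta)(s)\,\big(\sqrt{t-s}+|x-\bar x_{j}(s)|\big)^{-3}.
\]
According to \eqref{Layer}, these indices contribute at most $C(t-s)^{-1/2}(\mathcal{D}+\xi+\delta)(s)$. Finally $V_{i}-\bar v_{i}$ is estimated by integrating \eqref{DiffF}. Altogether,
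\[
\mathcal{D}(t)\leq C\big(\delta+\xi(t)\big)+C\int_{0}^{t}\frac{\mathcal{D}(s)}{\sqrt{t-s}}\,ds .
\]
As $\xi$ is nondecreasing, the singular version of Gronwall's lemma gives the result.
\end{proof}

\begin{Corollary} \label{CorMF}
Every $\eta$-solution on $[0,T']$ with datum $\z\in\mathcal{G}$ satisfies
\begin{equation} \label{MF}
\|U(t)-\bar u(t)\|_{\infty}+\max_{i}|Z_{i}(t)-\bar z_{i}(t)|\leq C\delta \quad\text{on } [0,T'],
\end{equation}
and $U$, $V_{i}$, $F_{i}$ and $X_{i}'$ are bounded by $C$.
\end{Corollary}

\begin{proof}
As long as $\xi\leq\sigma$, we have $\xi(t)\leq\eta T+\int_{0}^{t}\mathcal{D}\leq C\delta+C\int_{0}^{t}\xi$. Hence $\xi\leq C\delta<\sigma$, and we conclude by continuity.
\end{proof}

The bound on $X_{j}'$ gives $|X_{j}(t)-X_{j}(s)|\leq C\sqrt{t-s}$ for $s\leq t$. Consequently, for such solutions,
\begin{gather}
\label{Move1}
\Lambda\big(t-s,x-X_{j}(s)\big)\geq c\,\Lambda\big(t-s,x-X_{j}(t)\big),\\
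\label{Move2}
\int_{0}^{t}\Lambda\big(t-s,x-X_{j}(s)\big)^{-3}\,ds\leq\frac{C}{r+|x-X_{j}(t)|}.
\end{gather}

Our second estimate concerns the encounters between particles. To an $\eta$-solution on $[0,T']$ we associate
\[
b_{ij}:=\min_{[0,T']}|X_{i}-X_{j}|, \qquad I_{ij}:=\int_{0}^{T'}\frac{dt}{r+|X_{i}(t)-X_{j}(t)|}.
\]
Estimate \eqref{MF} does not resolve the relative motion of two particles whose initial states are very close. We monitor those pairs through the quantity
\begin{equation} \label{DefQ}
Q(t):=\sum_{i}\sum_{j\in\mathcal{N}_{i}}\int_{0}^{t}\frac{ds}{(r+|X_{i}(s)-X_{j}(s)|)^{2}}, \qquad
\mathcal{N}_{i}:=\{j\neq i:\ |z_{i}^{0}-z_{j}^{0}|<\beta\}.
\end{equation}
We say that an $\eta$-solution on $[0,T']$ is \emph{admissible} if its datum belongs to $\mathcal{G}$ and $Q(T')\leq4N^{7/4}$.

\begin{Lemma} \label{LemEncounters}
For an admissible $\eta$-solution and for every $i$, one has
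\begin{gather}
\label{Enc1}
\#\{j:\ b_{ij}<\ell\}\leq CN\ell \quad \text{for all } \ell\geq\sigma,\\
\label{Enc2}
\sum_{j\neq i}I_{ij}\leq CN, \qquad \max_{j\neq i}I_{ij}\leq CN^{39/40}.
\end{gather}
\end{Lemma}

\begin{proof}
By \eqref{MF}, the bounds \eqref{G1} and \eqref{Layer} remain true, with larger constants, when $\bar x_{j}$ is replaced by $X_{j}$. Let $\sigma\leq\ell\leq1$. If $b_{ij}<\ell$, then $|X_{i}-X_{j}|<C\ell$ at one of the times of $\ell\Z\cap[0,T']$. There are at most $C/\ell$ such times, and each of them accounts for at most $CN\ell^{2}$ indices $j$. This proves \eqref{Enc1}, which is trivial for $\ell>1$.

We split $I_{ij}=I_{ij}^{\flat}+I_{ij}^{\sharp}$, where $I_{ij}^{\flat}$ is the contribution of the times at which $|X_{i}-X_{j}|\geq\sigma$. Then $I_{ij}^{\flat}\leq T/\sigma\leq N^{39/40}$, and $\sum_{j}I_{ij}^{\flat}\leq CN$ by \eqref{Layer}. It remains to show that
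\begin{equation} \label{Sharp}
\sum_{j\neq i}I_{ij}^{\sharp}\leq CN^{39/40}.
\end{equation}
By \eqref{G1} at time $0$, the set $\mathcal{N}_{i}$ has at most $C_{0}N^{1/5}$ elements. The Cauchy-Schwarz inequality gives
\[
\sum_{j\in\mathcal{N}_{i}}I_{ij}\leq\big(C_{0}N^{1/5}\,T\,Q(T')\big)^{1/2}\leq CN^{39/40}.
\]
Now let $|z_{i}^{0}-z_{j}^{0}|\geq\beta$. We cut $[0,T']$ into at most $C$ intervals whose length is less than a small constant. Consider one of them, say $J$, and assume that it contains a time $t_{0}$ with $|X_{i}(t_{0})-X_{j}(t_{0})|<\sigma$. At that time $|\bar x_{i}-\bar x_{j}|\leq2\sigma$, whereas $|\bar z_{i}-\bar z_{j}|\geq c\beta$ by \eqref{BiLip}. Hence $w_{0}:=\bar v_{i}(t_{0})-\bar v_{j}(t_{0})$ satisfies
\[
|w_{0}|\geq\tfrac12|\bar z_{i}(t_{0})-\bar z_{j}(t_{0})|\geq c\beta .
\]
By \eqref{Char} and \eqref{BiLip} we have $|\bar v_{i}'-\bar v_{j}'|\leq C|w_{0}|$, so that $|\bar v_{i}-\bar v_{j}-w_{0}|\leq|w_{0}|/4$ on $J$. Using \eqref{MF} and $\eta+\delta\ll\beta$, we obtain
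\[
(X_{i}'-X_{j}')\cdot\frac{w_{0}}{|w_{0}|}\geq\frac{|w_{0}|}{2} \quad \text{almost everywhere on } J .
\]
Since $J$ is short, $X_{i}-X_{j}$ stays in $B(0,1/4)$ on $J$. Taking its component along $w_{0}$ as the new variable, we find
\[
\int_{J}\frac{dt}{r+|X_{i}-X_{j}|}\leq\frac{2}{|w_{0}|}\int_{-1}^{1}\frac{ds}{r+|s|}\leq\frac{C\ln N}{\beta}.
\]
Thus $I_{ij}^{\sharp}\leq C\beta^{-1}\ln N$. Moreover $I_{ij}^{\sharp}=0$ unless $b_{ij}<\sigma$. By \eqref{Enc1}, these indices contribute at most $CN\sigma\beta^{-1}\ln N=CN^{19/20}\ln N$ to the sum, and \eqref{Sharp} follows.
\end{proof}

\subsection{Comparison of two solutions}

The next proposition is the central estimate of the paper.

\begin{Proposition} \label{PropStab}
There is a constant $C_{1}$ such that, with $L:=e^{C_{1}\lambda}$, the following holds. Let $(X,V,U)$ and $(\tilde X,\tilde V,\tilde U)$ be admissible $\eta$-solutions on $[0,T']$ with data $\z$ and $\tilde\z$, and let $t\leq T'$.
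\begin{enumerate}
\item[(i)] One has $\max_{i}|Z_{i}(t)-\tilde Z_{i}(t)|\leq L\big(\eta+\max_{i}|z_{i}^{0}-\tilde z_{i}^{0}|\big)$.
\item[(ii)] Assume that $\eta=0$ and that $z_{j}^{0}=\tilde z_{j}^{0}$ for all $j\neq k$. Then for every $i\neq k$,
\[
\big|(Z_{k}-Z_{i})(t)-(\tilde Z_{k}-\tilde Z_{i})(t)\big|\geq L^{-1}|z_{k}^{0}-\tilde z_{k}^{0}| .
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
A hat denotes the difference between the two solutions, for instance $\hat F_{i}:=F_{i}-\tilde F_{i}$. We lift $\hat X_{i}$ to a continuous path in $\R^{2}$ such that $|\hat X_{i}(0)|$ is the distance between $x_{i}^{0}$ and $\tilde x_{i}^{0}$. For a function $g$ of time we set
\[
g^{*}(t):=\sup_{s\leq t}|g(s)|, \qquad [g]:=\int_{0}^{T'}e^{-\lambda t}|g(t)|\,dt .
\]
The norm $[\cdot]$ is submultiplicative for the convolution in time. We shall estimate
\[
y_{i}:=y_{i}^{0}+[\hat F_{i}], \qquad \text{where } y_{i}^{0}:=\lambda\big(|\hat z_{i}^{0}|+\eta\big).
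\]
Since $\hat V_{i}'=-\hat F_{i}$ and $|\hat X_{i}'|\leq|\hat V_{i}|+2\eta$, we have
\begin{equation} \label{Weighted}
e^{-\lambda t}\hat V_{i}^{*}(t)\leq y_{i}, \qquad
[\hat V_{i}^{*}]+e^{-\lambda t}\hat X_{i}^{*}(t)\leq C\lambda^{-1}y_{i}, \qquad
[\hat X_{i}^{*}]\leq C\lambda^{-2}y_{i}.
\end{equation}
The bounds of Corollary \ref{CorMF} are used throughout, as well as the relation $\lambda^{-2}\ln N=\lambda^{-2/3}$.

\medskip\noindent
\emph{Step 1. The regular part.} By \eqref{Duhamel}, \eqref{Ker2} and \eqref{Move2}, we can write $\hat S=\hat S_{1}+\hat S_{2}$ with
\begin{gather*}
\hat S_{1}(t,x)=\frac1N\sum_{j}\int_{0}^{t}G\big(t-s,x-X_{j}(s)\big)\hat F_{j}(s)\,ds,\\
|\hat S_{2}(t,x)|\leq\frac CN\sum_{j}\hat X_{j}^{*}(t)\Big(\frac{1}{r+|x-X_{j}(t)|}+\frac{1}{r+|x-\tilde X_{j}(t)|}\Big).
\end{gather*}
We have $\hat R=-\mathcal{B}(M)$, where $M:=U\otimes U-\tilde U\otimes\tilde U$ satisfies $|M|\leq C(|\hat R|+|\hat S_{1}|+|\hat S_{2}|)$. We insert this bound in \eqref{EstB}. For the term with $\hat S_{1}$ we use H\"older's inequality and
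\[
\|G(\tau)\|_{4}+\big\|(\sqrt{\tau}+|\cdot|)^{-3}\big\|_{4/3}\leq C\tau^{-3/4},
\]
noting that the convolution of $\tau^{-3/4}$ with itself is a multiple of $\tau^{-1/2}$. For the term with $\hat S_{2}$ we observe that, for any $x,x'\in\T^{2}$,
\[
\int_{\T^{2}}\frac{dy}{(\sqrt{\tau}+|x-y|)^{3}\,(r+|y-x'|)}\leq\frac{C}{\sqrt{\tau}}\min\Big(\frac1r,\frac{1}{\sqrt{\tau}}\Big),
\]
as one sees by treating separately the region $|y-x'|\leq\sqrt{\tau}$. The integral of the right hand side over $(0,T)$ is at most $C\ln N$. Therefore $\mathcal{R}(t):=\|\hat R(t)\|_{\infty}$ satisfies
\[
\mathcal{R}(t)\leq C\int_{0}^{t}\Big(\mathcal{R}(s)+\frac1N\sum_{j}|\hat F_{j}(s)|\Big)\frac{ds}{\sqrt{t-s}}+\frac{C\ln N}{N}\sum_{j}\hat X_{j}^{*}(t).
\]
Since $[t^{-1/2}]\leq C\lambda^{-1/2}$, the term with $\mathcal{R}$ on the right can be absorbed, and \eqref{Weighted} gives
\begin{equation} \label{EstR}
[\mathcal{R}]\leq\frac{C\lambda^{-1/2}}{N}\sum_{j}y_{j}.
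\end{equation}

\medskip\noindent
\emph{Step 2. The change of frame.} Fix $i$. The translation $\varphi_{t}(x):=x-\hat X_{i}(t)$ sends $X_{i}(t)$ to $\tilde X_{i}(t)$, and \eqref{Aux2} gives
\[
\hat F_{i}=\kappa_{N}\Big(\hat V_{i}-\big(\chi*(U-\tilde U\circ\varphi_{t})\big)(t,X_{i})\Big).
\]
By \eqref{Duhamel}, the convolution in this formula is equal to
\begin{equation} \label{Split}
\big((\chi*R)(t,X_{i})-(\chi*R)(t,\tilde X_{i})\big)+(\chi*\hat R)(t,\tilde X_{i})+\frac1N\sum_{j}\big(\mathcal{T}_{ij}^{1}+\mathcal{T}_{ij}^{2}\big),
\end{equation}
where
\begin{align*}
\mathcal{T}_{ij}^{1}(t)&:=\int_{0}^{t}K\big(t-s,X_{i}(t)-X_{j}(s)\big)\hat F_{j}(s)\,ds,\\
\mathcal{T}_{ij}^{2}(t)&:=\int_{0}^{t}\Big(K\big(t-s,X_{i}(t)-X_{j}(s)\big)-K\big(t-s,\tilde X_{i}(t)-\tilde X_{j}(s)\big)\Big)\tilde F_{j}(s)\,ds .
\end{align*}
We estimate these terms one after the other.
\begin{itemize}
\item We have $\|\nabla(\chi*R)(t)\|_{\infty}\leq C+C\int_{0}^{T}\|\nabla^{2}G(\tau)\|_{1}\,d\tau\leq C\ln N$. The first two terms of \eqref{Split} are thus bounded by $C\ln N\,|\hat X_{i}(t)|+C\mathcal{R}(t)$.

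\item For all $j$, including $j=i$, it follows from \eqref{Ker1} and \eqref{Move1} that
\[
|\mathcal{T}_{ij}^{1}(t)|\leq C\int_{0}^{t}k_{ij}(t-s)|\hat F_{j}(s)|\,ds, \qquad k_{ij}(\tau):=\frac{1}{\tau+r^{2}+b_{ij}^{2}} .
\]

\item For $j\neq i$, it follows from \eqref{Ker2} and \eqref{Move2} that
\[
|\mathcal{T}_{ij}^{2}(t)|\leq Ca_{ij}(t)\big(|\hat X_{i}(t)|+\hat X_{j}^{*}(t)\big), \qquad
a_{ij}:=\frac{1}{r+|X_{i}-X_{j}|}+\frac{1}{r+|\tilde X_{i}-\tilde X_{j}|}.
\]

\item For $j=i$ the last bound would cost a factor $1/r$, and we use instead a mechanism similar to that of \cite{GS}. The two arguments of $K$ differ by $\hat X_{i}(t)-\hat X_{i}(s)$, which is the mismatch between $\varphi_{s}$ and $\varphi_{t}$. It is at most $(t-s)(\hat V_{i}^{*}(t)+2\eta)$, and the factor $t-s$ makes the singularity of $\nabla K$ integrable uniformly in $r$:
\begin{equation} \label{Self}
|\mathcal{T}_{ii}^{2}(t)|\leq C\int_{0}^{t}\frac{|\hat X_{i}(t)-\hat X_{i}(s)|}{(t-s)^{3/2}}\,ds\leq C\big(\hat V_{i}^{*}(t)+\eta\big).
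\end{equation}
\end{itemize}
Set $\alpha_{i}:=\frac1N\sum_{j\neq i}a_{ij}$, so that $\int_{0}^{T'}\alpha_{i}\leq C$ by \eqref{Enc2}. We have proved that
\begin{equation} \label{Pointwise}
|\hat F_{i}(t)|\leq C|\hat V_{i}(t)|+C\big(\ln N+\alpha_{i}(t)\big)|\hat X_{i}(t)|+h_{i}(t),
\end{equation}
where
\[
h_{i}(t):=C\mathcal{R}(t)+\frac CN\Big(\sum_{j}\int_{0}^{t}k_{ij}(t-s)|\hat F_{j}(s)|\,ds+\sum_{j\neq i}a_{ij}(t)\hat X_{j}^{*}(t)+\hat V_{i}^{*}(t)+\eta\Big).
\]

\medskip\noindent
\emph{Step 3. The upper bound.} From \eqref{Weighted} and \eqref{EstR} we get
\begin{equation} \label{Esth}
[h_{i}]\leq\sum_{j}M_{ij}\,y_{j}, \qquad
M_{ij}:=\frac CN\Big(\lambda^{-1/2}+[k_{ij}]+\one_{j\neq i}\,\lambda^{-1}\int_{0}^{T'}a_{ij}\Big).
\end{equation}
We always have $[k_{ij}]\leq C\ln N$. Since $k_{ij}(\tau)\leq\tau^{-3/4}b_{ij}^{-1/2}$, we also have $[k_{ij}]\leq C\lambda^{-1/4}b_{ij}^{-1/2}$. We use the first bound if $b_{ij}<\sigma$ and the second one otherwise. By \eqref{Enc1} and the layer cake formula,
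\[
\frac1N\sum_{j}[k_{ij}]\leq C\sigma\ln N+C\lambda^{-1/4}\int_{0}^{1}\ell^{-1/2}\,d\ell\leq C\lambda^{-1/4}.
\]
Together with \eqref{Enc2}, this shows that
\begin{equation} \label{EstM}
\max_{i}\sum_{j}M_{ij}\leq C\lambda^{-1/4}\leq\frac14, \qquad \max_{i,j}M_{ij}\leq CN^{-1/40}.
\end{equation}
By \eqref{Weighted}, the first two terms on the right of \eqref{Pointwise} have a norm $[\cdot]$ bounded by $C(\lambda^{-1}+\lambda^{-2/3})y_{i}\leq y_{i}/2$. Hence
\begin{equation} \label{Linear}
y_{i}\leq2y_{i}^{0}+2\sum_{j}M_{ij}\,y_{j}.
\end{equation}
It follows from \eqref{EstM} that $\max_{i}y_{i}\leq4\max_{i}y_{i}^{0}$. In view of \eqref{Weighted}, this proves (i), and the same bound holds for the lifted differences.

\medskip\noindent
\emph{Step 4. The lower bound.} We now make the assumptions of (ii). If $|\hat z_{k}^{0}|\geq\sigma$, the claim follows from \eqref{BiLip} and \eqref{MF}, because $\bar z_{i}$ is the same for both data and $\delta\ll\sigma$. We can thus assume that $|\hat z_{k}^{0}|<\sigma$. By Step 3 the lifted differences are then small, so that we may compute distances in $\R^{4}$.

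We have $y_{i}^{0}=0$ for $i\neq k$, and $y_{k}\leq4\lambda|\hat z_{k}^{0}|$. By \eqref{Linear} and \eqref{EstM},
\[
\max_{i\neq k}y_{i}\leq\frac12\max_{i\neq k}y_{i}+CN^{-1/40}y_{k}.
\]
With \eqref{Esth}, this gives $\max_{i\neq k}y_{i}+[h_{k}]\leq C\lambda N^{-1/40}|\hat z_{k}^{0}|$, and therefore
\begin{equation} \label{Others}
\max_{i\neq k}|\hat Z_{i}(t)|+\int_{0}^{T'}h_{k}\leq e^{C\lambda}N^{-1/40}|\hat z_{k}^{0}| .
\end{equation}
Consider $\gamma:=\lambda|\hat X_{k}|+|\hat V_{k}|$. Since $\ln N\leq\lambda^{2}$, inequality \eqref{Pointwise} implies that $|\gamma'|\leq C(\lambda+\alpha_{k})\gamma+h_{k}$ almost everywhere. Gronwall's lemma, applied backward in time, yields
\[
|\hat z_{k}^{0}|\leq\gamma(0)\leq e^{C\lambda}\Big(\gamma(t)+\int_{0}^{T'}h_{k}\Big).
\]
For every constant $C$, the quantity $e^{C\lambda}N^{-1/40}$ tends to $0$. By \eqref{Others} the last integral can thus be absorbed, and $|\hat Z_{k}(t)|\geq e^{-C\lambda}|\hat z_{k}^{0}|$. Using \eqref{Others} once more, we get $|\hat Z_{i}(t)|\leq\frac12|\hat Z_{k}(t)|$ for $i\neq k$, and (ii) follows.
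\end{proof}

\subsection{Absence of close encounters}

In this subsection $(X,V,U)$ is the solution of the closed system on $[0,T]$, seen as a function of $\z$. We define
\[
\mathcal{G}_{t}:=\{\z\in\mathcal{G}:\ Q(t)\leq N^{7/4}\}, \qquad
\mathcal{E}_{N}:=\Big\{\z\in\mathcal{G}_{T}:\ \min_{i\neq j}\,\min_{[0,T]}|X_{i}-X_{j}|\geq2N^{-3}\Big\}.
\]

\begin{Proposition} \label{PropProba}
One has $\PP(\mathcal{E}_{N})\geq1-N^{-1/2}$.
\end{Proposition}

\begin{proof}
Fix $t\leq T$ and $i\neq k$, and freeze all the $z_{j}^{0}$ with $j\neq k$. By Proposition \ref{PropStab} (ii) with $T'=t$, the map $z_{k}^{0}\mapsto Z_{k}(t)-Z_{i}(t)$ is injective on the corresponding section of $\mathcal{G}_{t}$, and its inverse is $L$-Lipschitz. An $L$-Lipschitz map multiplies four-dimensional measure by at most $L^{4}$. By Fubini's theorem, we deduce that for every Borel function $\phi\geq0$,
\begin{equation} \label{Density}
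\EE\Big(\one_{\mathcal{G}_{t}}\,\phi\big(Z_{k}(t)-Z_{i}(t)\big)\Big)\leq\|f_{0}\|_{L^{\infty}}\,L^{4}\int_{\T^{2}\times\R^{2}}\phi .
\end{equation}

We first use this bound to control $Q$. If $\z\in\mathcal{G}$ and $k\in\mathcal{N}_{i}$, then $|V_{k}-V_{i}|\leq C\beta$ by \eqref{BiLip} and \eqref{MF}. We take $\phi(x,v)=(r+|x|)^{-2}\one_{|v|\leq C\beta}$ in \eqref{Density} and sum over all pairs. This gives
\[
\EE\big(\one_{\mathcal{G}_{t}}Q'(t)\big)\leq CL^{4}N^{2}\beta^{2}\ln N=CL^{4}N^{6/5}\ln N .
\]
The function $Q$ is nondecreasing, of class $C^{1}$, and $Q(0)=0$. On $\mathcal{G}\setminus\mathcal{G}_{T}$ we therefore have $\int_{0}^{T}\one_{\mathcal{G}_{t}}Q'(t)\,dt=N^{7/4}$. Hence
\[
\PP(\mathcal{G}\setminus\mathcal{G}_{T})\leq CL^{4}N^{6/5-7/4}\ln N=CL^{4}N^{-11/20}\ln N .
\]

Now let $\z\in\mathcal{G}_{T}\setminus\mathcal{E}_{N}$. As the velocities are bounded, there exist $i\neq k$ and $t\in N^{-3}\Z\cap[0,T]$ such that $|X_{k}(t)-X_{i}(t)|\leq CN^{-3}$ and $|V_{k}(t)-V_{i}(t)|\leq C$. There are at most $CN^{5}$ choices for $(i,k,t)$. Since $\mathcal{G}_{T}\subset\mathcal{G}_{t}$, each choice has probability at most $CL^{4}N^{-6}$ by \eqref{Density}. Thus $\PP(\mathcal{G}_{T}\setminus\mathcal{E}_{N})\leq CL^{4}N^{-1}$.

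Since $L=N^{o(1)}$, the proposition follows from these two bounds and Lemma \ref{LemTypical}.
\end{proof}

\section{Proof of Theorem \ref{ThmMain}}
\label{SecProof}

We come back to the rigid discs. The link with the previous section is the following statement, in which the auxiliary system is solved along the paths of a weak solution.

\begin{Proposition} \label{PropLink}
Let $\z\in\mathcal{G}$, and consider a weak solution of \eqref{FS1}-\eqref{FS3} on $[0,T_{0}]$, $T_{0}\leq T$, which starts from $\z$ and satisfies \eqref{Prepared}. Let $T'\in(0,T_{0}]$ be such that
\begin{equation} \label{HypLink}
|x_{i}-\bar x_{i}|\leq\sigma \quad\text{and}\quad |x_{i}-x_{j}|\geq N^{-3} \quad\text{on } [0,T'], \ \text{ for all } i\neq j .
\end{equation}
Let $(U,V)$ solve the auxiliary system along the paths $(x_{i})$. Then for almost every $t\leq T'$,
\[
\|u(t)-U(t)\|_{2}+\max_{i}|v_{i}(t)-V_{i}(t)|\leq N^{-4}.
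\]
\end{Proposition}

The proof occupies Subsections \ref{SubPriori} to \ref{SubEnergy}, where we work under the assumptions of this proposition. Note that the balls $B(x_{i}(t),r)$ are disjoint by \eqref{HypLink}.

\subsection{A priori estimates}
\label{SubPriori}

By Lemma \ref{LemMF}, \eqref{AuxEnergy}, \eqref{EI} and \eqref{Prepared}, we have for almost every $t\leq T'$
\begin{equation} \label{Bounds}
\|U\|_{\infty}+|V_{i}|+|F_{i}|\leq C, \qquad \frac1N\sum_{i}|v_{i}|^{2}\leq C, \qquad \int_{0}^{T'}\|\nabla U\|_{2}^{2}\leq C .
\end{equation}
In particular $|v_{i}|\leq C\sqrt{N}$. We also need some regularity in time.

\begin{Lemma} \label{LemTime}
One has
\begin{gather}
\label{Crude}
\|\nabla U\|_{\infty}+\|\partial_{t}U\|_{\infty}+|F_{i}'|\leq Cr^{-5} \quad\text{almost everywhere on } [0,T'],\\
\label{Fine}
\int_{0}^{T'}\|\partial_{t}U\|_{2}^{2}\leq Cr^{-1}, \qquad \int_{0}^{T'}|F_{i}'|^{2}\leq Cr^{-3}.
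\end{gather}
\end{Lemma}

\begin{proof}
Differentiating \eqref{Aux2}, we obtain
\begin{equation} \label{Fprime}
\kappa_{N}^{-1}F_{i}'=-F_{i}-(\chi*\partial_{t}U)(x_{i})-(v_{i}\cdot\nabla)(\chi*U)(x_{i}),
\end{equation}
where the last term is bounded by $Cr^{-1}|v_{i}|$.

The datum $U(0)$ and the right hand side of \eqref{Aux1} are bounded by $Cr^{-5}$ in $H^{4}$. Moreover $\|U\otimes U\|_{H^{4}}\leq C\|U\|_{\infty}\|U\|_{H^{4}}\leq C\|U\|_{H^{4}}$. The energy estimate in $H^{4}$ therefore gives $\|U\|_{H^{4}}\leq Cr^{-5}$, and the equation gives $\|\partial_{t}U\|_{H^{2}}\leq Cr^{-5}$. With \eqref{Fprime}, this proves \eqref{Crude}.

Next we multiply \eqref{Aux1} by $\partial_{t}U$, and we use \eqref{Fprime} to express $(\chi*\partial_{t}U)(x_{i})$. We get
\[
\|\partial_{t}U\|_{2}^{2}+\frac12\frac{d}{dt}\Big(\|\nabla U\|_{2}^{2}+\frac{1}{N\kappa_{N}}\sum_{i}|F_{i}|^{2}\Big)
\leq C\|\nabla U\|_{2}\|\partial_{t}U\|_{2}+\frac{C}{rN}\sum_{i}|v_{i}| .
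\]
The quantity in parentheses is bounded by $C$ at time $0$, so the first bound in \eqref{Fine} follows from \eqref{Bounds}. Finally \eqref{Fprime} shows that $|F_{i}'|\leq Cr^{-1}(\|\partial_{t}U\|_{2}+\sqrt{N})$, which gives the second one.
\end{proof}

\subsection{A test function}

We now correct $U$ near each disc, so as to obtain a field equal to $V_{i}$ in $\mathcal{S}_{i}(t)$. The main correction is
\[
A(t,x):=\frac1N\sum_{i}\Phi\big(x-x_{i}(t)\big)F_{i}(t).
\]
By \eqref{Phi1}, the remaining defect at the point $x_{i}(t)+y$ of $\mathcal{S}_{i}(t)$ is
\[
g_{i}(t,y):=V_{i}(t)-\frac{\mu_{1}}{N}F_{i}(t)-U\big(t,x_{i}(t)+y\big).
\]
This field is divergence free. It equals $\nabla^{\perp}\psi_{i}$, where $\psi_{i}(t,y):=\int_{0}^{1}g_{i}(t,\theta y)\cdot y^{\perp}\,d\theta$. We remove it by cutting off the stream function, as in \cite[Proposition 1]{GS}. Let $\zeta\in C_{c}^{\infty}(B(0,2))$ be equal to $1$ in $B(0,1)$, and set
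\begin{equation} \label{DefW}
W_{i}(t,y):=\nabla^{\perp}\big(\zeta(y/\eps)\,\psi_{i}(t,y)\big), \qquad W(t,x):=\sum_{i}W_{i}\big(t,x-x_{i}(t)\big).
\end{equation}
The field
\[
u^{a}:=U+A+W
\]
is Lipschitz in $(t,x)$, divergence free, and equal to $V_{i}(t)$ in $\mathcal{S}_{i}(t)$.

\begin{Lemma} \label{LemErrors}
One has $\|u^{a}\|_{\infty}\leq C$ and $\|A+W\|_{2}\leq Cr$ on $[0,T']$, and
\begin{equation} \label{Errors}
\int_{0}^{T'}\Big(\|\partial_{t}A\|_{8/7}^{2}+\|\partial_{t}W\|_{2}^{2}+\|\nabla W\|_{2}^{2}\Big)\leq Cr^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{Phi2} we have $\|\Phi\|_{2}\leq Cr$, $\|\Phi\|_{8/7}\leq Cr^{7/4}$ and $\|\nabla\Phi\|_{8/7}\leq Cr^{3/4}$. Recall also that $\|\Phi\|_{\infty}\leq CN$ and that the terms of $A$ have disjoint supports. Hence $\|A\|_{\infty}\leq C$, $\|A\|_{2}\leq Cr$ and
\[
\|\partial_{t}A\|_{8/7}\leq\frac CN\sum_{i}\big(r^{7/4}|F_{i}'|+r^{3/4}|v_{i}|\big).
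\]
The bound on $\partial_{t}A$ follows from \eqref{Fine} and \eqref{Bounds}.

To estimate $W$, we first show that $g_{i}(t,0)$ is small; this is the reason for the choice \eqref{KappaN}. Let $\dot U:=\partial_{t}U+(U\cdot\nabla)U$. We test \eqref{Aux1} against the columns of $\Phi(\cdot-x_{i})$. By \eqref{Phi1} and \eqref{Phi3},
\[
\int\Phi(x-x_{i})\,\dot U\,dx+(\nu_{\eps}*U)(x_{i})-(\chi*U)(x_{i})=\frac{\mu_{2}}{N}F_{i}.
\]
On the other hand $V_{i}-(\chi*U)(x_{i})=\frac{\mu_{1}+\mu_{2}}{N}F_{i}$ by \eqref{Aux2} and \eqref{KappaN}. Therefore
\[
g_{i}(t,0)=\int\Phi(x-x_{i})\,\dot U\,dx+(\nu_{\eps}*U-U)(x_{i}).
\]
Using \eqref{Bounds} and \eqref{Crude}, we deduce that for $|y|\leq2\eps$,
\[
|g_{i}|\leq C, \qquad |g_{i}|\leq Cr\|\dot U\|_{L^{2}(B(x_{i},r))}+C\eps r^{-5}, \qquad |\nabla g_{i}|+|\partial_{t}g_{i}|\leq Cr^{-6}.
\]
The field $W_{i}$ is supported in $B(0,2\eps)$. With suprema taken over this ball, it satisfies
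\[
|W_{i}|\leq C\sup|g_{i}|, \qquad |\partial_{t}W_{i}|\leq C\sup|\partial_{t}g_{i}|, \qquad |\nabla W_{i}|\leq C\sup\big(\eps^{-1}|g_{i}|+|\nabla g_{i}|\big).
\]
Summing over the disjoint balls, we obtain $\|W\|_{\infty}\leq C$, $\|W\|_{2}\leq C\sqrt{N}\eps$ and
\[
\|\nabla W\|_{2}^{2}\leq Cr^{2}\|\dot U\|_{2}^{2}+CN\eps^{2}r^{-12}, \qquad
\|\partial_{t}W\|_{2}^{2}\leq CN\|\nabla W\|_{2}^{2}+CN\eps^{2}r^{-12}.
\]
By \eqref{Fine} and \eqref{Bounds} we have $\int_{0}^{T'}\|\dot U\|_{2}^{2}\leq Cr^{-1}$. Since $\eps\leq e^{-cN}$, the time integrals of both quantities are at most $CNr\leq r^{1/2}$.
\end{proof}

We must also check that $u^{a}$ may be used in the weak formulation. Here and below we use that $2\int Du:D\phi=\int\nabla u:\nabla\phi$ for divergence free fields on $\T^{2}$.

\begin{Lemma} \label{LemTest}
For almost every $t\leq T'$,
\begin{equation} \label{WeakUa}
\int\rho(t)u(t)\cdot u^{a}(t)-\int\rho(0)u_{0}^{N}\cdot u^{a}(0)
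=\int_{0}^{t}\!\!\int\Big(\rho\,u\cdot\big(\partial_{t}u^{a}+(u\cdot\nabla)u^{a}\big)-\nabla u:\nabla u^{a}\Big).
\end{equation}
\end{Lemma}

\begin{proof}
In this proof $N$ is fixed. It suffices to prove \eqref{Weak} for $\phi=\theta(t)u^{a}$, where $\theta\in C_{c}^{\infty}([0,T'))$ is arbitrary. Near the $i$-th disc, in the variable $y=x-x_{i}(t)$, we write $\phi-\theta V_{i}=\nabla^{\perp}\Psi_{i}$ with $\Psi_{i}=0$ in the disc. The field $\nabla\Psi_{i}$ is Lipschitz in $(t,y)$ and vanishes in the disc. Consequently, in the layer $\eps\leq|y|\leq\eps+2h$, one has $\Psi_{i}=O(h^{2})$ and $|\nabla\Psi_{i}|+|\partial_{t}\Psi_{i}|=O(h)$.

Let $\zeta_{h}(y)$ be a cut-off function equal to $1$ for $|y|\leq\eps+h$ and to $0$ for $|y|\geq\eps+2h$, with $\nabla^{k}\zeta_{h}=O(h^{-k})$. The divergence free fields $\phi^{h}:=\phi-\sum_{i}\nabla^{\perp}(\zeta_{h}\Psi_{i})$ are Lipschitz uniformly in $h$. They coincide with $\phi$ outside the layers, and they equal $\theta V_{i}$ within distance $h$ of $\mathcal{S}_{i}(t)$. We extend $\phi^{h}$ to negative times by its initial value, and we mollify it in $(t,x)$ at a scale much smaller than $h$. As the paths $x_{i}$ are Lipschitz, the result does not depend on $x$ near each disc, so it is allowed in \eqref{Weak}. We remove the mollification and then let $h\to0$. In both limits the fields converge uniformly, and their derivatives converge boundedly almost everywhere. Hence \eqref{Weak} passes to the limit.
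\end{proof}

\subsection{Energy estimate: proof of Proposition \ref{PropLink}}
\label{SubEnergy}

Let $w:=u-u^{a}$, with $w(0):=u_{0}^{N}-u^{a}(0)$. In $\mathcal{S}_{i}(t)$ we have
\begin{equation} \label{InDisc}
\nabla u^{a}=0, \qquad \partial_{t}u^{a}=-F_{i}, \qquad w=v_{i}-V_{i}+\omega_{i}(x-x_{i})^{\perp}.
\end{equation}
Since $\int\rho|u^{a}|^{2}=\|u^{a}\|_{2}^{2}+(\frac1N-\pi\eps^{2})\sum_{i}|V_{i}|^{2}$ and $\div u=0$, it follows that
\[
\frac12\frac{d}{dt}\int\rho|u^{a}|^{2}=\int\rho\,u^{a}\cdot\big(\partial_{t}u^{a}+(u\cdot\nabla)u^{a}\big).
\]
We integrate this identity in time, add \eqref{EI} and subtract \eqref{WeakUa}. For almost every $t\leq T'$ we obtain
\begin{equation} \label{Relative}
\frac12\int\rho(t)|w(t)|^{2}+\int_{0}^{t}\|\nabla w\|_{2}^{2}\leq\frac12\int\rho(0)|w(0)|^{2}-\int_{0}^{t}\mathcal{I},
\end{equation}
where
\[
\mathcal{I}:=\int\rho\,w\cdot\big(\partial_{t}u^{a}+(u\cdot\nabla)u^{a}\big)+\int\nabla u^{a}:\nabla w .
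\]
The mean value of $w$ over $\mathcal{S}_{i}(t)$, and over its boundary, is $v_{i}-V_{i}$. Thus \eqref{InDisc}, \eqref{Phi3} and \eqref{Aux1} give respectively
\begin{align*}
\int(\rho-1)\,w\cdot\big(\partial_{t}u^{a}+(u\cdot\nabla)u^{a}\big)&=-\Big(\frac1N-\pi\eps^{2}\Big)\sum_{i}F_{i}\cdot(v_{i}-V_{i}),\\
\int\nabla A:\nabla w&=\frac1N\sum_{i}F_{i}\cdot\big(v_{i}-V_{i}-(\chi*w)(x_{i})\big),\\
\int w\cdot\big(\partial_{t}U+(U\cdot\nabla)U\big)+\int\nabla U:\nabla w&=\frac1N\sum_{i}F_{i}\cdot(\chi*w)(x_{i}).
\end{align*}
When we add these three identities, the terms with a factor $1/N$ cancel. What is left is
\[
\mathcal{I}=\pi\eps^{2}\sum_{i}F_{i}\cdot(v_{i}-V_{i})+\int w\cdot\partial_{t}(A+W)+\int\nabla W:\nabla w+\int w\cdot\big((u\cdot\nabla)u^{a}-(U\cdot\nabla)U\big).
\]
The first term is at most $CN\eps^{2}$ in absolute value, by \eqref{Bounds}. Since $H^{1}(\T^{2})\subset L^{8}(\T^{2})$, the next two are bounded by
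\[
C\big(\|w\|_{2}+\|\nabla w\|_{2}\big)\big(\|\partial_{t}A\|_{8/7}+\|\partial_{t}W\|_{2}+\|\nabla W\|_{2}\big).
\]
In the last term we integrate by parts. As $u^{a}$ and $U$ are bounded, we have $|u\otimes u^{a}-U\otimes U|\leq C(|w|+|A+W|)$. This term is therefore bounded by $C\|\nabla w\|_{2}(\|w\|_{2}+r)$.

At the initial time, \eqref{Prepared}, Lemma \ref{LemErrors} and the bound $\|\chi*u_{0}-u_{0}\|_{2}\leq Cr$ give
\[
\int\rho(0)|w(0)|^{2}=\|u_{0}^{N}-u^{a}(0)\|_{L^{2}(\mathcal{F}(0))}^{2}+\mathcal{J}\sum_{i}|\omega_{i}^{0}|^{2}\leq CN^{-10}.
\]
We insert these bounds in \eqref{Relative}, and we use Young's inequality and \eqref{Errors}. Since $r^{1/2}=N^{-10}$ and $\rho\geq1$, we arrive at
\[
\int\rho(t)|w(t)|^{2}\leq CN^{-10}+C\int_{0}^{t}\!\!\int\rho|w|^{2}.
\]
By Gronwall's lemma, $\int\rho|w|^{2}\leq CN^{-10}$ almost everywhere on $[0,T']$. This integral dominates both $\|w\|_{2}^{2}$ and $\frac1N\sum_{i}|v_{i}-V_{i}|^{2}$. Hence $\|u-U\|_{2}\leq CN^{-5}$ and $|v_{i}-V_{i}|\leq CN^{-9/2}$, which proves Proposition \ref{PropLink}. \qed

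\subsection{End of the proof of Theorem \ref{ThmMain}}

We take for $\mathcal{E}_{N}$ the set of Proposition \ref{PropProba}. Let $\z\in\mathcal{E}_{N}$, let $(X,V,U)$ be the solution of the closed system with datum $\z$, and consider a weak solution as in the theorem. Let $T'\in(0,T_{0}]$ be the largest time such that
\begin{equation} \label{Bootstrap}
\max_{i}|x_{i}-X_{i}|\leq\tfrac12N^{-3} \quad\text{on } [0,T'].
\end{equation}
By the definition of $\mathcal{E}_{N}$ and by \eqref{MF}, we have on $[0,T']$, for $i\neq j$,
\begin{equation} \label{Comparable}
|x_{i}-x_{j}|\geq\tfrac12|X_{i}-X_{j}|\geq N^{-3}, \qquad |x_{i}-\bar x_{i}|\leq C\delta\leq\sigma .
\end{equation}
Let $(\tilde U,\tilde V)$ solve the auxiliary system along the paths $(x_{i})$. By Proposition \ref{PropLink}, $((x_{i}),\tilde V,\tilde U)$ is an $N^{-4}$-solution on $[0,T']$ with datum $\z$. By \eqref{Comparable}, its functional \eqref{DefQ} is at most four times that of $(X,V,U)$. Both solutions are therefore admissible, and Proposition \ref{PropStab} (i) gives
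\[
\max_{i}|x_{i}-X_{i}|\leq LN^{-4}\leq\tfrac14N^{-3} \quad\text{on } [0,T'].
\]
This improves \eqref{Bootstrap}, so that $T'=T_{0}$ by continuity. The bound \eqref{NoCollision} is now contained in \eqref{Comparable}. The bound \eqref{Rate} follows from Proposition \ref{PropLink} and from Corollary \ref{CorMF} applied to $((x_{i}),\tilde V,\tilde U)$. \qed

\section{Appendix. Proof of Theorem \ref{ThmVNS}}

We rely on the following known result, see \cite{BDGM} for the construction and \cite{HMMM} for the two-dimensional theory; the value of $\kappa$ plays no role there. Assume that $u_{0}\in L^{2}(\T^{2})$ is divergence free and that $f_{0}\geq0$ is bounded with compact support. Then \eqref{VNS1}-\eqref{VNS2} has a unique global weak solution satisfying the energy inequality. It conserves the mass, $f$ is nonnegative and bounded on $[0,T]\times\T^{2}\times\R^{2}$, and $\bar u\in C([0,T];L^{2})\cap L^{2}(0,T;H^{1})$.

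It remains to check the regularity under assumption \eqref{Data}. For $k\geq2$ and $a>0$, let
\[
M_{k}(t):=\iint\min(|v|,a)^{k}f\,dv\,dx .
\]
Since $f$ is bounded, splitting the velocity integral at an optimal radius gives
\[
\int_{|v|<a}|v|^{l}f\,dv\leq C_{k}\Big(\int_{|v|<a}|v|^{k}f\,dv\Big)^{\frac{l+2}{k+2}} \qquad\text{for } 0\leq l\leq k .
\]
We test \eqref{VNS1} against $\min(|v|,a)^{k}$ and use this inequality with $l=k-1$. We obtain
\[
M_{k}'\leq C_{k}\|\bar u\|_{k+2}\,M_{k}^{\frac{k+1}{k+2}} .
\]
As $\bar u\in L^{2}(0,T;L^{q})$ for all $q<\infty$, each $M_{k}$ is bounded on $[0,T]$ uniformly in $a$. Consequently $\int(1+|v|)f\,dv$ belongs to $L^{\infty}(0,T;L^{q})$ for all $q<\infty$, and $\bar g\in L^{2}(0,T;L^{2})$.

Since $u_{0}\in H^{1}$, the classical theory of the planar Navier-Stokes equations yields $\bar u\in L^{\infty}(0,T;H^{1})$. Thus $\bar u\otimes\bar u$ and $\bar g$ belong to $L^{\infty}(0,T;L^{q})$ for all $q<\infty$. Duhamel's formula then gives $\bar u\in L^{\infty}(0,T;C^{1/2})$. The product $\bar u\otimes\bar u$ has the same regularity, and a second use of Duhamel's formula gives $\bar u\in L^{\infty}(0,T;W^{1,\infty})$. By interpolation with $C([0,T];L^{2})$, the field $\bar u$ is continuous.

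The vector field in \eqref{Char} is therefore Lipschitz in $(x,v)$. It follows that $f(t)$ is the image of $f_{0}$ by its flow, and that the support of $f$ stays bounded on $[0,T]$. \qed

\end{document}
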